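\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem}
\usepackage{booktabs,array}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=.3em,topsep=.4em,leftmargin=2em}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\title{Cyclicity of abelian planar and affine difference sets\\
via Jacobians modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Singer and Bose constructed planar and affine difference sets in cyclic
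groups, and it has long been conjectured that no other abelian groups
contain such sets. We prove both conjectures, together with their
analogue for neo-difference sets. We also show that a finite abelian
group with a nontrivial near-factorization is cyclic. The proofs use the
Jacobian of two derivations of a modular group ring. This Jacobian
vanishes on a unit and its inverse, and uniqueness of representation
turns its vanishing into a separate condition on each pair of elements.
\end{abstract}

\section{Introduction}

A subset $D$ of a finite abelian group $G$ is a \emph{planar difference
set} of order $n\ge2$ if $|D|=n+1$ and each nonzero element of $G$ equals
$a-b$ for exactly one pair $a,b\in D$. Then
\[
 |G|=n^2+n+1,
\]
and the translates of $D$ are the lines of a projective plane on whose
points $G$ acts regularly. Conversely, every abelian \emph{Singer group},
that is, every abelian point-regular collineation group of a finite
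projective plane, arises in this way.

Two variants describe collineation groups that fix a nonincident
point and line, or a triangle. In each, the differences of distinct
elements of $D$ list the elements outside certain subgroups, once each.
For an \emph{affine difference set} of order $n\ge2$, we have
$|G|=n^2-1$ and $|D|=n$, and one subgroup $N$ of order $n-1$ is omitted.
For a \emph{neo-difference set} of order $n\ge3$, we have $G=X\times X$
with $|X|=n-1$ and $|D|=n-2$, and the omitted subgroups are
\[
 H_1=X\times\{0\},\qquad H_2=\{0\}\times X,\qquad
 H_3=\{(s,s):s\in X\}.
\]
The three kinds of set correspond to types (a), (d), and (g) in the
classification of Dembowski and Piper~\cite{DP}; see the
survey~\cite{GJsurvey}.

For every prime power $n$, Singer~\cite{Singer} found a planar
difference set and Bose~\cite{Bose} an affine one, both in cyclic groups.
The set $\{(y,1-y):y\ne0,1\}$ is a neo-difference set over the cyclic
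group $X=\F_n^\times$. It is conjectured that these are the only abelian
examples up to equivalence; see~\cite{GJsurvey} and
\cite[Section~4]{EM}. This would imply that $n$ is a prime power and that
$G$, or $X$ in the third case, is cyclic.

Only partial results on the second conclusion have been available.
The multiplier theorem of Hall~\cite{Hall}, extended to abelian groups by
Bruck~\cite{Bruck}, excludes planar difference sets in many individual
groups, but it has remained open whether an abelian Singer group must be
cyclic. For affine difference sets, Arasu and Pott~\cite{AP} proved that
the Sylow $2$-subgroup is cyclic. The conjecture that all Sylow subgroups
are cyclic is the subject of~\cite{DH}, where Dizon-Garciano and Hiramine
give sufficient conditions. For neo-difference sets, the Sylow $2$- and
$3$-subgroups of $X$ are cyclic by results of Paige~\cite{Paige} and
Kantor~\cite{Kantor}; see also~\cite{GJneo}. For the neighbouring type
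(f), in which $|G|=n(n-1)$, Low and Schmidt~\cite{LS} recently obtained a
complete classification.

We establish cyclicity in all three cases, for every order $n$.

\begin{theorem}\label{thm:main}
\begin{enumerate}
 \item An abelian group containing a planar difference set is cyclic.
 Equivalently, every abelian Singer group of a finite projective plane
 is cyclic.
 \item An abelian group containing an affine difference set is cyclic.
 \item If $X$ is abelian and $X\times X$ contains a neo-difference set,
 then $X$ is cyclic.
\end{enumerate}
\end{theorem}

Like the usual proof of the multiplier theorem, our argument reduces a
group-ring equation modulo a prime $p$. Here, however, $p$ divides $|G|$
and not $n$. A homomorphism $G\to\F_p^2$ gives two derivations of
$\F_p[G]$, whose Jacobian vanishes on a unit and its inverse. A
difference set is a unit of this ring, and its inverse is known
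explicitly. Since differences are unique, each coefficient of the
Jacobian involves only a few elements of the set. In the planar case the
resulting equations put the image of the whole set on one line of
$\F_p^2$. Section~\ref{sec:example} checks the coefficient identities on
a set of order $7$.

The planar argument applies to any two sets whose nonzero sums are
represented uniquely (Theorem~\ref{thm:sums}), and this settles a problem
on factorizations. A \emph{near-factorization} of $G$ is a pair of subsets
with $A+B=G\setminus\{0\}$ and $|A||B|=|G|-1$. It is \emph{nontrivial} if
$|A|,|B|\ge2$. The question whether a noncyclic abelian group can have
one goes back to de Caen, Gregory, Hughes, and Kreher~\cite{CGHK}, who
excluded factors of size at most four and several families of groups.
Kreher, Martin, and Stinson~\cite{KMS} excluded all orders below $200$.
If instead zero has two representations $a+b$, and every other element
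has one, the pair is a \emph{$1$-overlapped factorization}. Such pairs
yield thin Lehman matrices; see~\cite{KLS}.

\begin{corollary}\label{cor:near}
Let $G$ be a finite abelian group.
\begin{enumerate}
 \item $G$ has a nontrivial near-factorization if and only if $G$ is
 cyclic and $|G|-1$ is composite.
 \item $G$ has a $1$-overlapped factorization if and only if $G$ is
 cyclic and $|G|+1$ is composite.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} reduces the prime power conjecture and the
classification of the three kinds of difference set to the cyclic case.
We do not settle those questions.

\section{Group rings and algebraic preliminaries}

\subsection{Difference sets in the group ring}

All groups are finite, abelian, and written additively. We write $x^g$
for the basis element of $\Z[G]$ indexed by $g$, and identify
$A\subset G$ with $\sum_{a\in A}x^a$. Put $A^*=\sum_{a\in A}x^{-a}$.
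Planar, affine, and neo-difference sets satisfy, respectively,
\begin{align}
 DD^*&=n+G,\label{eq:planar}\\
 DD^*&=n+G-N,\label{eq:affine}\\
 DD^*&=n+G-H_1-H_2-H_3.\label{eq:neo}
\end{align}
Each equation is unchanged when $D$ is translated. We keep the same
notation after reducing coefficients modulo a prime $p$. The Sylow
$p$-subgroup of $G$ is noncyclic exactly when $G$ has a homomorphism onto
\[
 V=\F_p^2.
\]

\subsection{The Jacobian bracket}

Fix a homomorphism $\pi=(\ell_1,\ell_2):G\to V$, and put
\[
 \omega(g,h)=\det(\pi(g),\pi(h))
 =\ell_1(g)\ell_2(h)-\ell_2(g)\ell_1(h).
\]
The linear maps $\partial_i$ given by $\partial_ix^g=\ell_i(g)x^g$ are
derivations of $\F_p[G]$, because the $\ell_i$ are additive. For
$E,F\in\F_p[G]$, define
\[
 \{E,F\}=(\partial_1E)(\partial_2F)-(\partial_2E)(\partial_1F).
\]
This is bilinear, and $\{x^g,x^h\}=\omega(g,h)x^{g+h}$. It is a modular
version of the standard Poisson bracket on Laurent polynomials in two
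variables, which is also Goldman's bracket for the
torus~\cite{Goldman}. We have $\{E,1\}=\{E,E\}=0$, so the product rule
gives
\begin{equation}\label{eq:leibniz}
 \{E,EF\}=E\{E,F\}.
\end{equation}

\begin{lemma}[Coefficients of the bracket]\label{lem:coeff}
For $A,B\subset G$ and $g\in G$, the coefficient of $x^g$ in $\{A,B\}$ is
\[
 \sum_{\substack{a\in A,\ b\in B\\a+b=g}}\omega(a,b)
 =\sum_{a\in A\cap(g-B)}\omega(a,g).
\]
In particular, $\{A,G\}=0$ if $\sum_{a\in A}\pi(a)=0$.
\end{lemma}
\begin{proof}
Expand by bilinearity and use $\omega(a,b)=\omega(a,a+b)$. For $B=G$, the
second sum is $\omega(\sum_{a\in A}a,g)$.
\end{proof}

\begin{lemma}[Vanishing of the bracket]\label{lem:vanish}
Let $p$ divide $|G|$. Suppose that $A\subset G$ and $F\in\F_p[G]$ satisfy
\[
 AF=c+\lambda G,\qquad c,\lambda\in\F_p,\quad c\ne0.
\]
If $\lambda=0$ or $\sum_{a\in A}\pi(a)=0$, then $\{A,F\}=0$.
\end{lemma}
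\begin{proof}
In $\F_p[G]$ we have $G\cdot G=|G|G=0$. Hence $c+\lambda G$ is a unit,
and so is its factor $A$. By~\eqref{eq:leibniz} and
Lemma~\ref{lem:coeff},
\[
 A\{A,F\}=\{A,c+\lambda G\}=\lambda\{A,G\}=0.
\]
Now cancel $A$.
\end{proof}

\section{Unique sums and cyclic Sylow subgroups}

The pairs in the next theorem are the $(1,\mu)$-fold factorizations
of~\cite{KLS}.

\begin{theorem}\label{thm:sums}
Let $A,B\subset G$ with $|A|,|B|\ge2$. Suppose that every nonzero element
of $G$ has exactly one representation $a+b$ with $a\in A$ and $b\in B$,
and that zero has $\mu$ such representations. Then the Sylow
$p$-subgroup of $G$ is cyclic for every prime $p\nmid\mu-1$.
\end{theorem}
\begin{proof}
Put $c=\mu-1$, so that
\begin{equation}\label{eq:sums}
 AB=c+G,\qquad |A||B|=c+|G|.
\end{equation}
Assume that $p\nmid c$ and that $\pi:G\to V$ is onto. Then $p$ divides
$|G|$ but not $|A|$. Choose $h\in G$ with
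$|A|\pi(h)=\sum_{a\in A}\pi(a)$. Replacing $(A,B)$ by $(A-h,B+h)$
preserves~\eqref{eq:sums} and makes $\sum_{a\in A}\pi(a)=0$.
Lemma~\ref{lem:vanish} now gives $\{A,B\}=0$.

Let $a\in A$ and $b\in B$. If $a+b\ne0$, uniqueness of representation
shows that $\omega(a,b)$ is the whole coefficient of $x^{a+b}$ in
$\{A,B\}$. If $a+b=0$, then $\omega(a,b)=\omega(a,-a)=0$. Thus
\begin{equation}\label{eq:parallel}
 \det(\pi(a),\pi(b))=0\qquad(a\in A,\ b\in B).
\end{equation}

If $\pi(A)$ and $\pi(B)$ each contain a nonzero vector,
then~\eqref{eq:parallel} puts both sets in one subspace of dimension one.
This is impossible, since $\pi(A)+\pi(B)$ contains every nonzero vector
of $V$. By symmetry we may therefore assume that $A\subset K=\ker\pi$.
A coset of $K$ other than $K$ is then a disjoint union of translates
$A+b$. Hence $|A|$ divides $|K|$, so it divides $|G|$, and
by~\eqref{eq:sums} it divides $c$. But $0\le\mu\le|A|$ gives
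$-1\le c\le|A|-1$. As $|A|\ge2$, this forces $c=0$, contrary to
$p\nmid c$.
\end{proof}

\section{Difference sets with omitted subgroups}

When subgroups are omitted from the differences, the inverse of $D$
acquires one correction term for each of them. Equation
\eqref{eq:parallel} is then replaced by a relation among several elements
of $D$.

\subsection{A collinearity lemma}

In this subsection, a line means an affine line in $V$. Condition (ii)
below resembles the condition on maps taking projective lines into
affine lines studied by Bogomolov and Tschinkel~\cite{BT}. We need only
a direct count.

\begin{lemma}\label{lem:collinear}
Let $m\ge1$, and let $Q$ be an abelian group of order $mp^2+2$. No map
$f:Q\setminus\{0\}\to V$ has both of the following properties.
\begin{enumerate}
 \item For every $w\ne0$ and $e\in V$, exactly $m$ elements
 $v\in Q\setminus\{0,-w\}$ satisfy $f(v+w)-f(v)=e$.
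 \item If $f(u)\ne f(v)$, then $f(u-v)$ lies on the line through $f(u)$
 and $f(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $f$ has both properties. By (ii),
\begin{equation}\label{eq:pencil}
 f(v+w)-f(v)=e\ne0\quad\Longrightarrow\quad
 f(v),\,f(v+w)\in f(w)+\F_pe.
\end{equation}
Applying (ii) with the two arguments exchanged puts $f(-w)$ on the same
line. By (i), we may do this for two independent vectors $e$, so
$f(-w)=f(w)$. Consequently, whenever $f(u)\ne f(t)$, the sum $u+t$ is
nonzero and $f(u+t)$ lies on the line through $f(u)$ and $f(t)$.

We next show that
\begin{equation}\label{eq:fiber}
 u\ne v,\quad f(u)=f(v)\quad\Longrightarrow\quad f(u-v)=f(u).
\end{equation}
Write $P=f(u)=f(v)$, $w=u-v$, and $R=f(w)$, and assume that $R\ne P$.
Let $L$ be the line through $P$ and $R$, and set
\[
 T=\{t\in Q\setminus\{0\}:f(t)\notin L\}.
\]
For $t\in T$, the elements $u+t$ and $v+t$ are nonzero, and their images
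lie on the line through $P$ and $f(t)$. This line misses $R$. Since
$(u+t)-(v+t)=w$, property (ii) forces $f(u+t)=f(v+t)$. Thus the equation
$f(s+w)=f(s)$ holds for $s=v$ and for every $s\in v+T$. By (i),
\[
 |T|+1\le m.
\]
On the other hand, there are $m(p^2-p)$ elements $s$ for which
$f(s+u)-f(s)$ lies outside the direction subspace of $L$. For each of
them,~\eqref{eq:pencil} shows that $f(s)$ and $f(s+u)$ are distinct
points of a line meeting $L$ only at $P$. Hence $s\in T$ or $s+u\in T$,
and
\[
 2|T|\ge m(p^2-p)\ge2m.
\]
The two bounds are incompatible, which proves~\eqref{eq:fiber}.

For any line $L$, put $Q_L=\{0\}\cup f^{-1}(L)$. By (ii),
\eqref{eq:fiber}, and $f(-w)=f(w)$, this set is closed under subtraction,
so it is a subgroup. Suppose that it contains some $w\ne0$. There are
$mp$ elements $v\notin\{0,-w\}$ for which $f(v+w)-f(v)$ belongs to the
direction subspace of $L$. All of them lie in $Q_L$,
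by~\eqref{eq:pencil} if that difference is nonzero and
by~\eqref{eq:fiber} if it is zero. Therefore $|Q_L|\ge mp+2$.

By (i), $f$ is not constant, so its image meets two distinct parallel
lines $L$ and $L'$. The subgroups $Q_L$ and $Q_{L'}$ intersect trivially.
It follows that
\[
 (mp+2)^2\le|Q_L||Q_{L'}|\le|Q|=mp^2+2,
\]
which is false.
\end{proof}

\subsection{Affine difference sets}

\begin{proposition}\label{prop:affine}
If $G$ contains an affine difference set, then for no prime $p$ is there
a homomorphism from $G$ onto $V$.
\end{proposition}
\begin{proof}
Let $D$ satisfy~\eqref{eq:affine}, and assume that $\pi:G\to V$ is onto.
Then $p\mid n^2-1$, so $p\nmid n$. The $n$ elements of $D$ lie in
distinct cosets of $N$, and $Q=G/N$ has order $n+1$. Translate $D$ so
that the one coset it misses is $N$. Then $DN=G-N$,
and~\eqref{eq:affine} becomes
\[
 D(D^*-N)=n.
\]
Lemma~\ref{lem:vanish}, with $\lambda=0$, gives
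\begin{equation}\label{eq:affinebracket}
 \{D,D^*\}=\{D,N\}.
\end{equation}

For $u\in Q\setminus\{0\}$, let $d_u$ be the element of $D$ in the coset
$u$, and put $f(u)=\pi(d_u)$. Take distinct nonzero $u,v\in Q$ and let
$g=d_u-d_v$. The only element of $D\cap(g+D)$ is $d_u$, and the only
element of $D\cap(g+N)$ is $d_{u-v}$. By Lemma~\ref{lem:coeff},
comparison of the coefficients of $x^g$ in~\eqref{eq:affinebracket} gives
$\omega(d_u,g)=\omega(d_{u-v},g)$, or
\[
 \det\bigl(f(u)-f(u-v),\,f(u)-f(v)\bigr)=0.
\]
Thus $f$ has property (ii) of Lemma~\ref{lem:collinear}. We distinguish
three cases according to the dimension of $\pi(N)$.

Suppose first that $\pi(N)=0$. Then $f$ is the restriction of a
homomorphism from $Q$ onto $V$. Choose $u,v$ with $f(u)=(1,0)$ and
$f(v)=(0,1)$. The point $f(u-v)=(1,-1)$ is not on the line through these
two points, a contradiction.

Suppose next that $\pi(N)$ has dimension one. Then $p$ divides
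$|N|=n-1$. It also divides $|Q|=n+1$, because $Q$ maps onto $V/\pi(N)$.
Hence $p=2$. Call $u\in Q$ odd if its image in $V/\pi(N)\simeq\F_2$ is
nonzero. If $u,u'$ are distinct odd elements, then $v=u-u'$ is nonzero
and not odd, so $f(v)$ differs from both $f(u)$ and $f(u')$. The line
through $f(u)$ and $f(v)$ has only two points and contains
$f(u-v)=f(u')$. Therefore $f(u')=f(u)$. There are $(n+1)/2$ odd elements,
so the differences $d_u-d_{u'}$ give
\[
 \frac{n+1}2\cdot\frac{n-1}2=\frac{|G|}4
\]
distinct nonzero elements of $\ker\pi$. This is impossible, as $\ker\pi$
has order $|G|/4$.

Finally, suppose that $\pi(N)=V$, and put $m=(n-1)/p^2$, so that
$|Q|=mp^2+2$. Fix $w\ne0$ in $Q$. As $v$ ranges over
$Q\setminus\{0,-w\}$, the differences $d_{v+w}-d_v$ list the coset $w$
once. The map $\pi$ takes each value $m$ times on this coset. Hence $f$
also has property (i) of Lemma~\ref{lem:collinear}, contradicting that
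lemma.
\end{proof}

\subsection{Neo-difference sets}

Let $D\subset G=X\times X$ satisfy~\eqref{eq:neo}. Its $n-2$ elements lie
in distinct cosets of $H_i$, so $D$ misses exactly one coset $C_i$ of
$H_i$. Since $C_1$ and $C_2$ intersect, we may translate $D$ so that
$C_1=H_1$ and $C_2=H_2$. Then
\begin{equation}\label{eq:graph}
 D=\{(s,\theta(s)):s\in X\setminus\{0\}\},\qquad
 C_3=\{(s,t):s-t=\eps\}
\end{equation}
for a permutation $\theta$ of $X\setminus\{0\}$ and some $\eps\in X$.
The map $s\mapsto s-\theta(s)$ is a bijection from $X\setminus\{0\}$ to
$X\setminus\{\eps\}$.

\begin{lemma}\label{lem:neo}
Let $p\mid n-1$, and let $\pi:G\to V$ be a homomorphism with
$\sum_{a\in D}\pi(a)=0$. For every $g\in G$,
\begin{equation}\label{eq:neocoeff}
 \sum_{a\in D\cap(g+D)}\omega(a,g)
 =\sum_{i=1}^3\ \sum_{a\in D\cap(g+C_i)}\omega(a,g).
\end{equation}
\end{lemma}
\begin{proof}
We have $DH_i=G-C_i$. Multiplying by $x^{-c_i}$, with $c_i\in C_i$, gives
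$DC_i^*=G-H_i$. Hence~\eqref{eq:neo} yields
\[
 D(D^*-C_1^*-C_2^*-C_3^*)=n-2G.
\]
By Lemma~\ref{lem:vanish}, $\{D,D^*\}=\sum_i\{D,C_i^*\}$. Apply
Lemma~\ref{lem:coeff} to each term.
\end{proof}

\begin{proposition}\label{prop:neo}
If $X\times X$ contains a neo-difference set, then for no prime $p$ is
there a homomorphism from $X$ onto $V$.
\end{proposition}
\begin{proof}
Assume that $\rho:X\to V$ is onto, and write $n-1=mp^2$. Use the
normalization~\eqref{eq:graph}. Each vector of $V$ has $m$ preimages and
the vectors of $V$ sum to zero, so $\sum_{s\in X}\rho(s)=0$. Summing
$\rho(s-\theta(s))$ over $s\ne0$ therefore gives $\rho(\eps)=0$. It also
follows that $\pi(s,t)=\rho(s)$ satisfies the hypothesis of
Lemma~\ref{lem:neo}.

Fix $s\ne0$, put $t=s-\theta(s)-\eps\ne0$, and take $g=(t,0)$
in~\eqref{eq:neocoeff}. Since $g\in H_1\setminus\{0\}$, both
$D\cap(g+D)$ and $D\cap(g+C_1)$ are empty. The only element of $D$ in
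$g+C_2$ is $(t,\theta(t))$, which contributes
$\det(\rho(t),\rho(t))=0$. The only element of $D$ in $g+C_3$ is
$(s,\theta(s))$, which contributes $\det(\rho(s),\rho(t))$. As
$\rho(t)=\rho(s)-\rho(\theta(s))$, we obtain
\begin{equation}\label{eq:steinberg}
 \det\bigl(\rho(s),\rho(\theta(s))\bigr)=0\qquad(s\ne0).
\end{equation}
This is an analogue of the Steinberg relation between $y$ and $1-y$ in a
field.

Let $\ell:X\to\F_p$ be the first coordinate of $\rho$, and let $M$ count
the $s\ne0$ with $\ell(s)=\ell(\theta(s))=0$. By~\eqref{eq:steinberg},
every $s$ with $\ell(s)=0$ and $\rho(s)\ne0$ is counted. Thus
\begin{equation}\label{eq:lower}
 p^2M\ge p^2(p-1)m=(p-1)(n-1).
\end{equation}
For an upper bound, let $\zeta$ be a primitive complex $p$th root of
unity, and define characters of $G$ by
$\chi_{ij}(s,t)=\zeta^{i\ell(s)+j\ell(t)}$ for $i,j\in\F_p$.
Orthogonality gives $p^2M=\sum_{i,j}\chi_{ij}(D)$. The trivial character
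contributes $n-2$. There are $3(p-1)$ nontrivial characters with $i=0$,
$j=0$, or $i+j=0$. Each contributes $-1$, because $s$, $\theta(s)$, and
$s-\theta(s)$ each run through all of $X$ except one element of
$\ker\ell$. The other $(p-1)(p-2)$ characters are nontrivial on $H_1$,
$H_2$, and $H_3$, so $|\chi_{ij}(D)|=\sqrt n$ by~\eqref{eq:neo}. Hence
\[
 p^2M\le n-2-3(p-1)+(p-1)(p-2)\sqrt n.
\]
Together with~\eqref{eq:lower}, this gives
\[
 (p-2)\bigl(n-1-(p-1)\sqrt n\bigr)\le2-3p<0.
\]
But $\sqrt n>p$, so $n-1=(\sqrt n-1)(\sqrt n+1)>(p-1)\sqrt n$, and the
left side is nonnegative. This contradiction completes the proof.
\end{proof}

\section{Cyclicity and the main theorem}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Let $D\subset G$ be a planar difference set of order $n$.
By~\eqref{eq:planar}, Theorem~\ref{thm:sums} applies with $A=D$, $B=-D$,
and $\mu-1=n$. No prime divisor of $|G|=n^2+n+1$ divides $n$. Thus every
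Sylow subgroup of $G$ is cyclic, and so is $G$. This proves (i).

A noncyclic finite abelian group maps onto $\F_p^2$ for some prime $p$.
Parts (ii) and (iii) therefore follow from
Propositions~\ref{prop:affine} and~\ref{prop:neo}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:near}}]
In (i) we have $\mu=0$. In (ii) we have $\mu=2$, which already forces
$|A|,|B|\ge2$. In both cases $\mu-1=\pm1$, so $G$ is cyclic by
Theorem~\ref{thm:sums}, and $|G|+\mu-1=|A||B|$ is composite.

Conversely, let $r,s\ge2$ and $B=\{0,r,\ldots,(s-1)r\}$. The sums from
$\{1,\ldots,r\}$ and $B$ list $1,\ldots,rs$ once, giving a
near-factorization modulo $rs+1$. The sums from $\{0,\ldots,r-1\}$ and
$B$ list $0,\ldots,rs-1$ once, giving a $1$-overlapped factorization
modulo $rs-1$.
\end{proof}

\section{Two examples modulo 3}\label{sec:example}

The form $\omega$ vanishes identically on a cyclic group. The group
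$X\times X$ of a neo-difference set is not cyclic, so it provides a
nontrivial check of the identities above.

\subsection{A neo-difference set of order 7}

Identify $\F_7^\times$ with $X=\Z/6\Z$ by logarithms to the base $3$.
The pairs $(y,1-y)$ become
\[
 D=\{(1,5),(2,3),(3,2),(4,4),(5,1)\}.
\]
The values of $s-\theta(s)$ are $2,5,1,0,4$, so $\eps=3$. Let $\pi$
reduce both coordinates modulo $3$. The elements of $D$ sum to $(3,3)$,
so Lemma~\ref{lem:neo} applies. In the table, $a$ is the element of
$D\cap(g+D)$ and $a_i$ is the element of $D\cap(g+C_i)$. A dash marks an
empty intersection, which contributes zero.

\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ccccccc}
\toprule
$g$ & $a$ & $a_1$ & $a_2$ & $a_3$ & $\omega(a,g)$ & $\omega(a_1+a_2+a_3,g)$\\
\midrule
$(5,2)$ & $(1,5)$ & $(3,2)$ & $(5,1)$ & $(4,4)$ & $1$ & $1$\\
$(5,1)$ & $(2,3)$ & $(5,1)$ & $(5,1)$ & $(3,2)$ & $2$ & $2$\\
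$(3,5)$ & $(4,4)$ & $(1,5)$ & $(3,2)$ & $(3,2)$ & $2$ & $2$\\
$(2,4)$ & $(1,5)$ & $(4,4)$ & $(2,3)$ & $(3,2)$ & $0$ & $0$\\
$(1,0)$ & -- & -- & $(1,5)$ & $(5,1)$ & $0$ & $0$\\
\bottomrule
\end{tabular}
\end{center}

The last two columns agree, as~\eqref{eq:neocoeff} requires. The final
row has $g\in H_1$, the case used in Proposition~\ref{prop:neo}.

\subsection{The role of uniqueness}

In $G=\F_3^2$, with $\pi$ the identity, take
\[
 A=\{\pm(1,0),\pm(0,1)\},\qquad B=\{\pm(1,1),\pm(1,-1)\}.
\]
Then $AB=2G-2$ and the elements of $A$ sum to zero, so
Lemma~\ref{lem:vanish} still gives $\{A,B\}=0$. Each coefficient away
from zero is now a sum of two terms. For instance,
\[
 (1,0)=(0,1)+(1,-1)=(0,-1)+(1,1),
\]
and the corresponding determinants are $-1$ and $1$. They cancel, and
\eqref{eq:parallel} fails. Thus Theorem~\ref{thm:sums} becomes false if
every nonzero element is represented twice. Its hypothesis $p\nmid\mu-1$
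is also needed, as the two coordinate axes of $\F_p^2$ show.

\begin{thebibliography}{99}

\bibitem{AP}
K.~T. Arasu and A. Pott,
\emph{On quasiregular collineation groups of projective planes},
Des. Codes Cryptogr. \textbf{1} (1991), 83--92.

\bibitem{BT}
F. Bogomolov and Y. Tschinkel,
\emph{Commuting elements in Galois groups of function fields},
in Motives, Polylogarithms and Hodge Theory, Part I,
International Press, 2002, 75--120.

\bibitem{Bose}
R.~C. Bose,
\emph{An affine analogue of Singer's theorem},
J. Indian Math. Soc. (N.S.) \textbf{6} (1942), 1--15.

\bibitem{Bruck}
R.~H. Bruck,
\emph{Difference sets in a finite group},
Trans. Amer. Math. Soc. \textbf{78} (1955), 464--481.

\bibitem{CGHK}
D. de Caen, D.~A. Gregory, I.~G. Hughes, and D.~L. Kreher,
\emph{Near-factors of finite groups},
Ars Combin. \textbf{29} (1990), 53--63.

\bibitem{DP}
P. Dembowski and F. Piper,
\emph{Quasiregular collineation groups of finite projective planes},
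Math. Z. \textbf{99} (1967), 53--75.

\bibitem{DH}
A.~V. Dizon-Garciano and Y. Hiramine,
\emph{On Sylow subgroups of abelian affine difference sets},
Des. Codes Cryptogr. \textbf{22} (2001), 157--163.

\bibitem{EM}
S. Eberhard and F. Manners,
\emph{The apparent structure of dense Sidon sets},
arXiv:2107.05744.

\bibitem{GJsurvey}
D. Ghinelli and D. Jungnickel,
\emph{Finite projective planes with a large abelian group},
in Surveys in Combinatorics 2003, London Math. Soc. Lecture Note Ser.
\textbf{307}, Cambridge Univ. Press, 2003, 175--237.

\bibitem{GJneo}
D. Ghinelli and D. Jungnickel,
\emph{On finite projective planes in Lenz--Barlotti class at least I.3},
Adv. Geom., Special Issue (2003), S28--S48.

\bibitem{Goldman}
W.~M. Goldman,
\emph{Invariant functions on Lie groups and Hamiltonian flows of surface
group representations},
Invent. Math. \textbf{85} (1986), 263--302.

\bibitem{Hall}
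M. Hall, Jr.,
\emph{Cyclic projective planes},
Duke Math. J. \textbf{14} (1947), 1079--1090.

\bibitem{Kantor}
W.~M. Kantor,
\emph{Projective planes of type I-4},
Geom. Dedicata \textbf{3} (1974), 335--346.

\bibitem{KLS}
D.~L. Kreher, S. Li, and D.~R. Stinson,
\emph{The theory of $(\lambda,\mu)$-fold factorizations of groups},
arXiv:2610.15826.

\bibitem{KMS}
D.~L. Kreher, W.~J. Martin, and D.~R. Stinson,
\emph{Uniqueness and explicit computation of mates in
near-factorizations},
arXiv:2411.15890.

\bibitem{LS}
J.~J. Low and B. Schmidt,
\emph{Projective planes with abelian collineation groups of type (f) are
Desarguesian},
arXiv:2611.20974.

\bibitem{Paige}
L.~J. Paige,
\emph{Neofields},
Duke Math. J. \textbf{16} (1949), 39--60.

\bibitem{Singer}
J. Singer,
\emph{A theorem in finite projective geometry and some applications to
number theory},
Trans. Amer. Math. Soc. \textbf{43} (1938), 377--385.

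\end{thebibliography}

\end{document}
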